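\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\la{\langle}
\def\ra{\rangle}
\def\ve{\varepsilon}
\def\bk{\mathbf k}
\def\cH{\mathcal H}
\def\test{\mathcal FC_b^2}
\def\near{\mathrm{near}}
\def\far{\mathrm{far}}

\begin{document}

\title[The uniqueness threshold for Kolmogorov operators]
{The uniqueness threshold for Kolmogorov operators of fluid equations
with white noise invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Kolmogorov operators, defined on cylindrical functions, of
stochastic evolution equations whose quadratic drift preserves white noise.
A second moment bound on the drift is shown to imply $L^1$- and
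$L^2$-uniqueness whenever the dissipation has higher order than the drift.
For the two-dimensional Navier--Stokes equation with space-time white noise
we obtain $L^p$-uniqueness for every viscosity and every finite $p$; this was
known for $p=1$ and large viscosity. We also show that the condition on the
order is sharp. For modified quasi-geostrophic equations close to the SQG
equation, $L^2$-uniqueness fails below the critical order, and the Liouville
operator of the inviscid equation has infinite deficiency indices.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The purpose of this paper is to decide when the Kolmogorov operator of an
equation of the form
\begin{equation}\label{sde}
dX(t)=\Big(-\nu(-\Delta)^\theta X(t)+B(X(t))\Big)dt
+\sqrt{2\nu}\,(-\Delta)^{\theta/2}dW_t,\quad t\ge0,
\end{equation}
is determined by its values on cylindrical functions. Here $X(t)$ is a
distribution of mean zero on the torus $\T^d$, $(W_t)_{t\ge0}$ is a
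cylindrical Wiener process, and $B$ is a quadratic vector field that formally
preserves the law $\mu$ of spatial white noise. The main example is the
vorticity form of the two-dimensional Navier--Stokes equation driven by
space-time white noise, where $\mu$ is the enstrophy measure.

\medskip\noindent
Es-Sarhir and Stannat \cite{ES} deduced $L^1$-uniqueness of Kolmogorov
operators from moment estimates for the invariant measure, combined with a
one-sided Lipschitz condition on the drift. Their theorem covers Burgers
equations, but it requires the drift to take values in the underlying Hilbert
space, and this excludes the enstrophy measure. For that measure the
uniqueness problem has a long history. The operators were introduced in
\cite{AFH,AC}. Solutions of the Navier--Stokes equation were constructed and
shown to be pathwise unique in \cite{DD02,AF04}. Partial results on the
operator are contained in \cite{FG,AF02,St}, and Sauer \cite{Sa} proved its
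$L^1$-uniqueness for sufficiently large viscosity. As far as we know, this is
the best result to date. For recent progress on symmetric operators, which
are of a different nature, see \cite{Na}.

\medskip\noindent
We show that a moment estimate alone is sufficient. Suppose that the $k$-th
Fourier coefficient of $B$ has $L^2(\mu)$-norm $O(|k|^z)$. If $2\theta>z$, the
Kolmogorov operator is $L^p$-unique for $1\le p\le2$ and every $\nu>0$
(Theorem \ref{unique}). For the Navier--Stokes nonlinearity we obtain all
$\nu>0$, all $\theta>\frac12$ and all $p<\infty$ (Theorem \ref{NS}).

\medskip\noindent
Our second main result is that uniqueness can break down exactly at
$2\theta=z$, although $\mu$ is Gaussian and every component of the drift has
moments of all orders (Theorem \ref{nonunique}). This happens for the modified
surface quasi-geostrophic (SQG) equations, whose white noise solutions were
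studied in \cite{NPST,FS,LZ}, when they are close enough to the SQG equation
(Theorem \ref{SQG}). In particular, the Liouville operator of the inviscid
equation is not essentially skew-adjoint. We are not aware of an earlier
non-uniqueness result for the operator of a fluid equation with a Gaussian
invariant measure. The counterexample reaches neither $p=1$ nor the Euler
nonlinearity, and these two cases remain open below the critical order.

\medskip\noindent
Both results rest on the Wiener chaos decomposition of the drift. This tool,
and the observation that the drift may lose powers of the number operator,
are taken from Gubinelli and Perkowski \cite{GP}; see also \cite{GT,LZ,GPP}.
These works prove uniqueness among solutions that satisfy an a priori energy
estimate. Here we have to treat arbitrary $L^2$-solutions of the adjoint
equation. We show that their energy grows at most polynomially in the order of
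the chaos, whereas the energy identity forces a nonzero solution to grow
faster. For the counterexample we cancel an error at frequency $k$ by the
interaction of two much higher frequencies, and iterate. The idea comes from
convex integration \cite{DS,MS}, but in our linear setting the iteration is a
Neumann series. The case $p>2$ uses a Feynman--Kac weight, a device due to
Da Prato and Debussche \cite{DD07}.

\bigskip\noindent
We write $x=\sum_k x_ke^{ik\cdot\xi}$, $x_{-k}=\overline{x_k}$. All
frequencies range over $\Z^d_*=\Z^d\setminus\{0\}$. Our standing assumptions
are the following.

\begin{enumerate}
\item[${\bf (H_0)}$] $\nu\ge0$, $\theta>0$, and $\mu$ is the centered Gaussian
measure with $\int x_kx_l\,d\mu=\delta_{k,-l}$.

\item[${\bf (H_1)}$] $B_k(x)=\sum_{l+m=k}c(l,m)x_lx_m$, where
$c(l,m)=c(m,l)=\overline{c(-l,-m)}$, $c(l,-l)=0$, and
\begin{equation}\label{cyclic}
c(k,l)+c(l,m)+c(m,k)=0\quad\mbox{if }k+l+m=0 .
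\end{equation}

\item[${\bf (H_2)}$] There exist $z\ge0$ and $C<\infty$ such that for all $k$
$$
\int|B_k|^2\,d\mu=2\sum_{l+m=k}|c(l,m)|^2\le C|k|^{2z}.
$$
\end{enumerate}

\noindent
Identity \eqref{cyclic} expresses the conservation law $\la B(x),x\ra=0$.
Since $B_k$ lies in the second chaos, it belongs to $L^p(\mu)$ for all
$p<\infty$. Let $\test$ be the space of $C_b^2$-functions of finitely many
Fourier coefficients, and let $\partial_k=\partial/\partial x_k$. The
Kolmogorov operator of \eqref{sde} is
$$
L\varphi=\nu\sum_k|k|^{2\theta}\big(\partial_k\partial_{-k}\varphi
-x_k\partial_k\varphi\big)+\sum_kB_k\,\partial_k\varphi,
\qquad\varphi\in\test .
$$
We call $L$ \emph{$L^p$-unique} if its closure generates a $C_0$-semigroup on
$L^p(\mu)$. In that case no other $C_0$-semigroup has a generator extending
$L$.

\section{Chaos estimates for the drift}\label{chaos}

\noindent
In this section we compute $L$ on each Wiener chaos and prove the inequality
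on which both main results depend. In the complex space $L^2(\mu)$, with norm
$\|\cdot\|$, put $a_k=\partial_k$ and $a_k^*=x_k-\partial_{-k}$. The $n$-th
chaos $\cH_n$ is identified with the symmetric kernels in
$\ell^2((\Z^d_*)^n)$ through the isometry
$$
f\mapsto (n!)^{-1/2}\sum_{\bk}f(\bk)\,a^*_{k_1}\cdots a^*_{k_n}1,
\qquad\bk=(k_1,\dots,k_n).
$$
Polynomials in finitely many $x_k$ correspond to finitely supported kernels.

\medskip\noindent
A \emph{splitting} $\bk\to\bk'$ is the choice of an index $i$ and of an
ordered pair $(l,m)$ with $l+m=k_i$. The tuple $\bk'$ is obtained from $\bk$
by replacing $k_i$ with $l,m$. For $f\in\cH_n$ and $g\in\cH_{n+1}$ define
\begin{align*}
(\Gamma f)(k_1,\dots,k_{n+1})&=\frac1{\sqrt{n+1}}\sum_{i\ne j}
c(k_i,k_j)\,f\big(k_i+k_j,(k_r)_{r\ne i,j}\big),\\
(\Gamma^*g)(\bk)&=\sqrt{n+1}\sum_{\bk\to\bk'}\overline{c(l,m)}\,g(\bk').
\end{align*}
Both expressions vanish for $n=0$. They are defined pointwise, the second sum
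being absolutely convergent by ${\bf (H_2)}$, but they need not be square
summable. We have $\la\Gamma f,g\ra=\la f,\Gamma^*g\ra$ whenever the double
sum converges absolutely. Finally, let $S$ be multiplication by
$S(\bk)=\sum_i|k_i|^{2\theta}$. Note that $S\ge n$ on $\cH_n$.

\begin{proposition}\label{decomp}
On polynomials, $L=-\nu S+\Gamma-\Gamma^*$.
\end{proposition}

\begin{proof}
The first sum in $L$ equals $-\nu\sum_k|k|^{2\theta}a_k^*a_k=-\nu S$. In the
second sum insert $x_l=a_l^*+a_{-l}$. Since $a_{-l}$ and $a_m^*$ commute for
$l+m\ne0$, we obtain
$$
\sum_{k+l+m=0}c(l,m)\big(a_l^*a_m^*a_{-k}+2a_l^*a_{-m}a_{-k}
+a_{-l}a_{-m}a_{-k}\big).
$$
The first term is $\Gamma$. On a polynomial the other two are finite sums. The
third vanishes by \eqref{cyclic}. After symmetrization in $m$ and $k$, the
second has coefficient $c(l,m)+c(l,k)=-\overline{c(-m,-k)}$, so it equals
$-\Gamma^*$.
\end{proof}

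\noindent
Let $\mathcal S$ be a set of splittings defined by a condition on
$(\bk,\bk')$ that does not depend on the order of the entries. We write
$\Gamma_{\mathcal S}$ and $\Gamma^*_{\mathcal S}$ for the operators in which
only these splittings are kept.

\begin{proposition}\label{schur}
Let $u\ge0$ be a symmetric function on $(\Z^d_*)^{n+1}$. Let
$\pi(l,m;\bk')>0$ be symmetric in $\bk'$ and satisfy
$\sum_{i\ne j}\pi(k_i',k_j';\bk')\le1$. Then for $f\in\cH_n$
\begin{equation}\label{schurest}
\|u\,\Gamma_{\mathcal S}f\|^2\le\sum_{\bk}|f(\bk)|^2
\sum_{(\bk\to\bk')\in\mathcal S}\frac{u(\bk')^2|c(l,m)|^2}{\pi(l,m;\bk')} .
\end{equation}
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality,
$$
|\Gamma_{\mathcal S}f(\bk')|^2\le\frac1{n+1}\sum_{i\ne j}
\frac{|c(k'_i,k'_j)|^2}{\pi(k_i',k_j';\bk')}
\big|f\big(k'_i+k'_j,(k'_r)_{r\ne i,j}\big)\big|^2,
$$
where only terms from $\mathcal S$ occur. Multiply by $u(\bk')^2$ and sum over
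$\bk'$. The $n(n+1)$ pairs $(i,j)$ contribute equally. We thus get $n$ times
the sum over the splittings of $k_1$, which by symmetry is the right hand side
of \eqref{schurest}.
\end{proof}

\begin{cor}\label{relative}
Let $a=\max(\frac12,\frac z{2\theta})$ and $0\le s\le a$. There is a constant
$C$ such that for $n\ge1$, $f\in\cH_n$ and $g\in\cH_{n+1}$
$$
\|S^{s-a}\Gamma f\|\le Cn\|S^sf\|,\qquad
\|S^{s-a}\Gamma^*g\|\le Cn\|S^sg\| .
$$
The same bounds hold with $|c|$ in place of $c$.
\end{cor}

\begin{proof}
Every splitting satisfies $S(\bk)\le2^{2\theta}S(\bk')$. Moreover,
$\sum_i|k_i|^{2z}\le S(\bk)^{2a}$, because $z\le2\theta a$ and $2a\ge1$. The
first bound therefore follows from ${\bf (H_2)}$ and \eqref{schurest} with
$u=S^{s-a}$ and $\pi=\frac1{n(n+1)}$. The second is dual to the first with
$a-s$ in place of $s$.
\end{proof}

\section{A priori estimates on weak solutions}

\noindent
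We call $h\in\bigcup_{q>1}L^q(\mu)$ a \emph{weak solution} if
\begin{equation}\label{weak}
\int(\varphi-L\varphi)\,h\,d\mu=0\quad\mbox{for all }\varphi\in\test .
\end{equation}
Since $L$ is a real operator, the real and imaginary parts of a weak solution
are again weak solutions. No differentiability of $h$ is assumed.

\begin{lemma}\label{hierarchy}
We have $\int L\varphi\,d\mu=0$ for $\varphi\in\test$. A function
$h=\sum_nh_n\in L^2(\mu)$, $h_n\in\cH_n$, is a weak solution if and only if
$h_0=0$ and, pointwise,
\begin{equation}\label{hier}
(1+\nu S)h_n=\Gamma^*h_{n+1}-\Gamma h_{n-1},\qquad n\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix finitely many Fourier modes. By H\"older's inequality, $L$ is continuous
from the Gaussian Sobolev space $W^{2,4}$ in these variables to $L^2(\mu)$.
Polynomials and $C_b^2$-functions are both dense in that space. Hence we may
replace $\test$ by the polynomials, and both assertions follow from
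Proposition \ref{decomp}.
\end{proof}

\noindent
The drift is not a small perturbation of $\nu S$, because of the factor $n$ in
Corollary \ref{relative}. Nevertheless, regularity can be gained at a
polynomial cost.

\begin{proposition}\label{poly}
Let $\nu>0$ and $2\theta>z$, and let $h\in L^2(\mu)$ be a weak solution. Then
there are $C,r<\infty$ such that
$$
\|S^{1/2}h_n\|\le Cn^r\quad\mbox{for all }n\ge1 .
$$
\end{proposition}

\begin{proof}
We have $\frac12\le a<1$. Suppose that $\|S^sh_n\|\le Cn^r$ for all $n\ge1$
and some $s\in[0,a]$. Then \eqref{hier} and Corollary \ref{relative} give
$$
\nu\|S^{s+1-a}h_n\|\le\|S^{s-a}\Gamma^*h_{n+1}\|+\|S^{s-a}\Gamma h_{n-1}\|
\le C'n^{r+1}.
$$
The hypothesis holds for $s=r=0$. Each step increases $s$ by $1-a$, and it can
be repeated as long as $s<\frac12$. After finitely many steps $s\ge\frac12$.
\end{proof}

\section{Maximal dissipativity above the critical order}

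\noindent
The operator $L$ is a diffusion operator for which $\mu$ is infinitesimally
invariant. It is therefore dissipative in $L^p(\mu)$, $1\le p<\infty$, and a
semigroup generated by its closure is Markovian (see
\cite[Chapter 1, Appendix B]{Eb}). By the Lumer--Phillips theorem, $L$ is
$L^p$-unique if and only if $(1-L)(\test)$ is dense in $L^p(\mu)$. This means
that $0$ is the only weak solution in $L^{p'}(\mu)$, where
$\frac1p+\frac1{p'}=1$.

\begin{proposition}\label{liouville}
Let $\nu>0$ and $2\theta>z$. Then every weak solution $h\in L^2(\mu)$
vanishes.
\end{proposition}

\begin{proof}
Put $d_n=\|S^{1/2}h_n\|^2$, $D_n=d_1+\dots+d_n$ and
$\Phi_n=\mathrm{Re}\,\la\Gamma h_n,h_{n+1}\ra$. By Proposition \ref{poly},
$D_n$ is finite and grows at most polynomially. Corollary \ref{relative} with
$s=\frac a2$ shows that the double sum defining $\Phi_n$ converges absolutely.
Since $S\ge n$ on $\cH_n$, it also gives
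\begin{equation}\label{flux}
|\Phi_n|\le Cn\|S^{a/2}h_n\|\,\|S^{a/2}h_{n+1}\|\le Cn^a(d_n+d_{n+1}).
\end{equation}
Taking the scalar product of \eqref{hier} with $h_n$, we find
$$
\|h_n\|^2+\nu d_n=\Phi_n-\Phi_{n-1},\qquad\Phi_0=0 .
$$
Summation and \eqref{flux} yield $\nu D_n\le Cn^a(D_{n+1}-D_{n-1})$, and hence
$$
D_{n+1}\ge\Big(1+\frac{\nu}{Cn^a}\Big)D_{n-1},\qquad n\ge2 .
$$
If some $D_n$ were positive, then $D_n\ge c\exp(cn^{1-a})$ for some $c>0$ and
all large $n$. As $a<1$, this contradicts the polynomial bound. Thus $h=0$.
\end{proof}

\noindent
Since $L^{p'}(\mu)\subset L^2(\mu)$ for $p\le2$, we arrive at our first main
result.

\begin{theorem}\label{unique}
Assume ${\bf (H_0)}$--${\bf (H_2)}$ with $\nu>0$ and $2\theta>z$. Then $L$ is
$L^p$-unique for $1\le p\le2$. Its closure $\bar L$ generates a Markovian
$C_0$-semigroup of contractions $(P_t)_{t\ge0}$ with invariant measure $\mu$.
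\end{theorem}

\begin{cor}\label{martingale}
In the situation of Theorem \ref{unique}, let $X$ be a progressively
measurable process such that $\varphi(X(t))-\int_0^tL\varphi(X(s))\,ds$ is an
$(\mathcal F_t)$-martingale for all $\varphi\in\test$. Suppose that the laws
of $X(t)$ have $\mu$-densities which are bounded in $L^2(\mu)$, locally
uniformly in $t$. Then
$$
\E\big(f(X(t))\mid\mathcal F_s\big)=P_{t-s}f(X(s)),\qquad
s\le t,\quad f\in L^2(\mu).
$$
In particular, the law of $X(0)$ determines the finite dimensional
distributions of $X$.
\end{cor}

\begin{proof}
Let $Z$ be bounded and $\mathcal F_s$-measurable. The functionals
$m_r(f)=\E(Zf(X(r)))$, $s\le r\le t$, are uniformly bounded on $L^2(\mu)$.
Hence the identity $m_r(f)=m_s(f)+\int_s^rm_\tau(\bar Lf)\,d\tau$ extends from
$\test$ to $D(\bar L)$. It follows that $r\mapsto m_r(P_{t-r}f)$ is constant
for $f\in D(\bar L)$, and by density for all $f\in L^2(\mu)$.
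\end{proof}

\section{Failure of maximal dissipativity}

\noindent
We now construct nonzero weak solutions for $2\theta\le z$. In this section we
assume in addition:

\begin{enumerate}
\item[${\bf (A_0)}$] $\frac32\le z\le2$, and there is $K\ge1$ such that for
all $k$
$$
\sum_{l+m=k}\frac{|c(l,m)|^2}{|l||m|}\le K^2|k|^{2z-2}.
$$
\item[${\bf (A_1)}$] There is $\Lambda>0$ such that for all $k$
$$
b(k)^2:=\sum_{l+m=k,\ |l|,|m|\ge4|k|}|c(l,m)|^2\ge\Lambda^2|k|^{2z}.
$$
\item[${\bf (A_2)}$] Either $\nu=0$, or $2\theta<z$, or $2\theta=z$ and
$\nu\le K$.
\end{enumerate}

\noindent
The sum in ${\bf (A_0)}$ discounts pairs with $|l|,|m|\gg|k|$, while the sum
in ${\bf (A_1)}$ does not. Thus $\Lambda/K$ is large if many scales contribute
comparably to $B_k$. Below, $C$ denotes absolute constants.

\medskip\noindent
For $\bk\in(\Z^d_*)^n$, $n\ge1$, put
$$
|\bk|_1=\sum_i|k_i|,\qquad|\bk|_\infty=\max_i|k_i|,\qquad
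\sigma(\bk)=\frac{|\bk|_1}{|\bk|_\infty}.
$$
Roughly, $\sigma$ counts the entries near the top frequency. It will take over
the role of $n$. Every splitting satisfies
\begin{equation}\label{split}
|\bk|_1\le|\bk'|_1,\qquad|\bk|_\infty\le2|\bk'|_\infty,\qquad
\sigma(\bk')\le2+2\sigma(\bk).
\end{equation}
We call a splitting \emph{near} if $|\bk'|_\infty\le2|\bk|_\infty$, and
\emph{far} otherwise. For near splittings $\sigma(\bk)\le2\sigma(\bk')$. Fix
$\kappa\ge1$ and define the weights
$$
w(\bk)=\kappa^n|\bk|_\infty^{-z}e^{\sigma(\bk)},\qquad
v(\bk)=\kappa^ne^{3\sigma(\bk)}.
$$
Errors will be measured with $w$, and corrections with $v$. Since
$S(\bk)\le\sigma(\bk)|\bk|_\infty^{\max(1,2\theta)}$, assumption
${\bf (A_2)}$ allows us to choose $M$ with
\begin{equation}\label{diag}
1+\nu S(\bk)\le2K\sigma(\bk)|\bk|_\infty^z
\quad\mbox{if }|\bk|_\infty\ge M .
\end{equation}

\begin{lemma}\label{remainder}
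Let $f=\sum_{n\ge1}f_n$ be supported in $\{|\bk|_\infty\ge M\}$. Then
$$
\big\|w\,(1+\nu S+\Gamma-\Gamma^*_\near)f\big\|\le CK\kappa\|vf\| .
$$
\end{lemma}

\begin{proof}
The term $(1+\nu S)f$ is covered by \eqref{diag}. For the other two, apply
Proposition \ref{schur} with $\pi(l,m;\bk')=|l||m|/|\bk'|_1^2$. Since
$2z-2\ge1$, we have $\sum_i|k_i|^{2z-2}\le|\bk|_1^{2z-2}$. By ${\bf (A_0)}$,
we obtain $\|u\,\Gamma_{\mathcal S}f\|\le K\|\tilde uf\|$ for any two weights
such that
\begin{equation}\label{crit}
u(\bk')\,|\bk'|_1\,|\bk|_1^{z-1}\le\tilde u(\bk)
\quad\mbox{for all }(\bk\to\bk')\in\mathcal S .
\end{equation}
Write $\sigma=\sigma(\bk)$ and $\sigma'=\sigma(\bk')$. For $u=w$ and an
arbitrary splitting, \eqref{split} bounds the left hand side of \eqref{crit}
by
$$
2\kappa^{n+1}\sigma\sigma'e^{\sigma'}\le C\kappa\,v(\bk).
$$
Hence $\|w\,\Gamma f\|\le CK\kappa\|vf\|$. For $u=1/v$ and a near splitting,
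the left hand side of \eqref{crit} is at most
$$
\kappa^{-n}e^{-3\sigma'}\big(2\sigma'|\bk|_\infty\big)^z
\le C\kappa^{-n}e^{-2\sigma'}|\bk|_\infty^z\le\frac C{w(\bk)} .
$$
Hence $\|v^{-1}\Gamma_\near g\|\le CK\|w^{-1}g\|$ for finitely supported $g$.
By duality, $\|w\,\Gamma_\near^*f\|\le CK\|vf\|$.
\end{proof}

\noindent
Next we construct a right inverse of $\Gamma^*_\far$. A splitting of $k_i$
into $l,m$ is called \emph{special} if $|k_i|=|\bk|_\infty$ and
$|l|,|m|\ge4|k_i|$. In this case $l$ and $m$ are the two largest entries of
$\bk'$. So $\bk'$ determines $(l,m)$ and $\bk$ up to order. Let $N(\bk)$ be
the number of indices $i$ with $|k_i|=|\bk|_\infty$. For a symmetric kernel
$g$ of order $n\ge1$ we set
$$
(Tg)(\bk')=\frac{c(l,m)\,g(\bk)}{\sqrt{n+1}\,N(\bk)\,b(l+m)^2}
$$
if $\bk'$ arises, up to order, from a special splitting of $\bk$, and
$(Tg)(\bk')=0$ otherwise.

\begin{lemma}\label{inverse}
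If $\|wg\|<\infty$, then $\|v\,Tg\|\le C\kappa\Lambda^{-1}\|wg\|$ and
$\Gamma^*_\far Tg=g$.
\end{lemma}

\begin{proof}
We may assume that $g$ has order $n$. There are $n(n+1)/2$ choices for the
positions of the two largest entries of $\bk'$. By symmetry,
$$
\|v\,Tg\|^2=\frac12\sum_\bk\frac{|g(\bk)|^2}{N(\bk)^2}
\sum_{\bk\to\bk'\ \mathrm{special}}\frac{v(\bk')^2|c(l,m)|^2}{b(l+m)^4}.
$$
A special splitting has $\sigma(\bk')\le2+\frac14\sigma(\bk)$, so that
$v(\bk')\le e^6\kappa|\bk|_\infty^zw(\bk)$. For each of the $N(\bk)$ possible
indices $i$, the sum of $|c(l,m)|^2b(k_i)^{-4}$ over $(l,m)$ equals
$b(k_i)^{-2}\le\Lambda^{-2}|\bk|_\infty^{-2z}$. This proves the inequality.

Special splittings are far. Conversely, let $\bk\to\bk'$ be a far splitting
with $(Tg)(\bk')\ne0$. By the definition of $T$, the two largest entries of
$\bk'$ both have modulus at least $\frac45|\bk'|_\infty$. As the splitting is
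far, neither of them is an entry of $\bk$. They are therefore the two new
entries, and the splitting is special. Consequently,
$$
(\Gamma^*_\far Tg)(\bk)=\frac{g(\bk)}{N(\bk)}
\sum_{\bk\to\bk'\ \mathrm{special}}\frac{|c(l,m)|^2}{b(l+m)^2}=g(\bk).
$$
\end{proof}

\begin{proposition}\label{construction}
There is an absolute constant $C_0$ with the following property. If
$\Lambda\ge C_0K\kappa^2$, then for every $k$ with $|k|\ge2M$ there is a weak
solution $h\in L^{1+\kappa^2}(\mu)$ whose component in the first chaos is
$x_k$.
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the Hilbert space of sequences $g=(g_n)_{n\ge1}$ of
symmetric kernels supported in $\{|\bk|_\infty\ge M\}$, with norm $\|wg\|$.
Put
$$
R=(1+\nu S+\Gamma-\Gamma^*_\near)T .
$$
For $g\in\mathcal X$, the kernel $Tg$ is supported in
$\{|\bk|_\infty\ge4M\}$, and hence $Rg$ is supported in
$\{|\bk|_\infty\ge2M\}$. By Lemmas \ref{remainder} and \ref{inverse}, $R$ maps
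$\mathcal X$ into itself with norm at most $CK\kappa^2/\Lambda$. This is at
most $\frac12$ if $C_0$ is large enough. Lemma \ref{inverse} also gives the
pointwise identity
\begin{equation}\label{parametrix}
(1+\nu S+\Gamma-\Gamma^*)Tg=-(I-R)g,\qquad g\in\mathcal X .
\end{equation}
Let $g=(1+\nu S+\Gamma-\Gamma^*)x_k$. Since $\Gamma^*x_k=0$, we have
$g\in\mathcal X$ by \eqref{split} and Lemma \ref{remainder}. Define
$$
h=x_k+T(I-R)^{-1}g .
$$
Then $\sum_n\kappa^{2n}\|h_n\|^2\le\|vh\|^2<\infty$. By \eqref{parametrix},
$h$ satisfies \eqref{hier}, so it is a weak solution. Nelson's hypercontractive
inequality \cite{Ne},
$$
\|h\|_{L^q(\mu)}^2\le\sum_n(q-1)^n\|h_n\|^2,\qquad q\ge2,
$$
shows that $h\in L^{1+\kappa^2}(\mu)$. Finally, $T$ takes values in the
chaoses of order at least two, so $h_1=x_k$.
\end{proof}

\noindent
This leads to our second main result.

\begin{theorem}\label{nonunique}
Assume ${\bf (H_0)}$--${\bf (H_2)}$ and ${\bf (A_0)}$--${\bf (A_2)}$. Let
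$1<p<\infty$ and suppose that $\Lambda\min(1,p-1)\ge C_0K$. Then the closure
of $(1-L)(\test)$ has infinite codimension in $L^p(\mu)$, so $L$ is not
$L^p$-unique. Moreover, infinitely many $C_0$-semigroups on $L^2(\mu)$ have a
generator extending $L$.
\end{theorem}

\begin{proof}
Take $\kappa^2=\max(1,p'-1)$. The weak solutions of Proposition
\ref{construction} are linearly independent and belong to
$L^{p'}(\mu)\cap L^2(\mu)$. This proves the first assertion, and also shows
that $L$ is not $L^2$-unique. By Phillips's theorem, a densely defined
dissipative operator on a Hilbert space has an extension that generates a
contraction semigroup. The space $\test$ is not a core for this extension.
If a subspace of the domain of a generator is not a core, then the restriction
to it has infinitely many extensions which are generators
\cite[A-II, Theorem 1.33]{Ar}.
\end{proof}

\section{Applications}

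\noindent
Let $d=2$ and $0<\ve\le1$, and consider the transport nonlinearity
\begin{equation}\label{active}
B(x)=-u\cdot\nabla x,\qquad u=\nabla^\perp(-\Delta)^{-\frac{1+\ve}2}x,
\qquad\nabla^\perp=(\partial_{\xi_2},-\partial_{\xi_1}).
\end{equation}
For $\ve=1$ this is the Euler nonlinearity in vorticity form. For $\ve<1$ it
is the modified SQG nonlinearity, and $\ve=0$ would give the SQG equation. The
coefficients are
$$
c(l,m)=\tfrac12\,(l^\perp\cdot m)\big(|l|^{-1-\ve}-|m|^{-1-\ve}\big).
$$
They satisfy ${\bf (H_1)}$, because
$k^\perp\cdot l=l^\perp\cdot m=m^\perp\cdot k$ if $k+l+m=0$. Now let $l+m=k$
and $|m|\le|l|$. Then $|l^\perp\cdot m|\le|k||m|$ and $|l|-|m|\le|k|$. The mean
value theorem gives
\begin{equation}\label{kernel}
|c(l,m)|\le|k|\,|m|^{-\ve}\min\Big(1,\frac{|k|}{|m|}\Big).
\end{equation}
Summing over $m$, we obtain
\begin{equation}\label{moment}
\int|B_k|^2\,d\mu\le
\begin{cases}
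C_\ve|k|^{4-2\ve}&\mbox{if }0<\ve<1,\\
C|k|^2\log(2|k|)&\mbox{if }\ve=1 .
\end{cases}
\end{equation}
Thus ${\bf (H_2)}$ holds with $z=2-\ve$ if $\ve<1$, and with every $z>1$ if
$\ve=1$.

\subsection{Stochastic Navier--Stokes equation}

For $\ve=\theta=1$, equation \eqref{sde} is the vorticity form of
$$
du=(\nu\Delta u-u\cdot\nabla u-\nabla\mathrm p)\,dt+\sqrt{2\nu}\,dW_t,
\qquad\operatorname{div}u=0,
$$
with space-time white noise. Theorem \ref{unique} applies for every $\nu>0$,
and more generally for every $\theta>\frac12$. The next proposition removes
the restriction $p\le2$.

\begin{proposition}\label{allp}
Let $\ve=1$, $\nu>0$, $\theta>\frac12$ and $2<p<\infty$. Then every weak
solution $h\in L^{p'}(\mu)$ vanishes.
\end{proposition}

\begin{proof}
Choose $\delta\in(0,\frac14)$ with $\gamma:=\frac{1+3\delta}{2\theta}<1$, an
even integer $r>2/\delta$, and an integer $n$ with $\gamma<1-\frac1n$. Write
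$\|x\|_s=\|(-\Delta)^{s/2}x\|_{L^r(\T^2)}$. The projections $\Pi_N$ onto the
frequencies in $[-N,N]^2$ are uniformly bounded in these norms. We have
$B(x)=-\operatorname{curl}\operatorname{div}(u\otimes u)$. Functions with
finite norm $\|\cdot\|_{2\delta}$ are H\"older continuous of an order larger
than $\delta$, and so they are multipliers for $\|\cdot\|_{-\delta}$. The
symmetric bilinear form associated with $B$ therefore satisfies
\begin{equation}\label{bilinear}
\|B(x,y)\|_{-2-\delta}\le C\|x\|_{-1-\delta}\|y\|_{-1+2\delta}.
\end{equation}

Let $B^N=\Pi_NB\circ\Pi_N$. Denote by $X^x$ the corresponding Galerkin
approximation of \eqref{sde} started at $x$, and by $L^N$ its generator. Since
$B^N$ is divergence free and $\la B^N(x),x\ra=0$, this diffusion is
conservative and preserves the projection of $\mu$. Fix $\varphi\in\test$,
$\tau>0$ and $\eta>0$. Put $V(x)=\|x\|_{-1-\delta}^{rn}$ and, for large $N$,
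$$
f_t(x)=\E\Big(\varphi(X^x(t))\exp\Big(-\eta\int_0^tV(X^x(s))\,ds\Big)\Big).
$$
Then $|f_t|\le\|\varphi\|_\infty$. For $t>0$ the function $f$ is smooth and
solves $\partial_tf=L^Nf-\eta Vf$.

We first estimate $Df_t$ uniformly in $N$. Let $J(t)$ be the derivative of
$X^x(t)$ in the direction $y$. By \eqref{bilinear} and the smoothing property
of the linear part,
$$
\|J(t)\|_{-1+2\delta}\le Ct^{-\gamma}\|y\|_{-2-\delta}
+C\int_0^t(t-s)^{-\gamma}\|X^x(s)\|_{-1-\delta}\|J(s)\|_{-1+2\delta}\,ds .
$$
For $j(t)=t^\gamma\|J(t)\|_{-1+2\delta}$ and $t\le\tau$, H\"older's inequality
gives
$$
j(t)^n\le C\|y\|_{-2-\delta}^n+C\int_0^t\|X^x(s)\|_{-1-\delta}^n\,j(s)^n\,ds .
$$
By Gronwall's lemma,
$j(t)\le C\|y\|_{-2-\delta}\exp(C\int_0^t\|X^x(s)\|^n_{-1-\delta}\,ds)$. The
function $C\|x\|_{-1-\delta}^n-\eta V(x)$ is bounded above. Differentiating
the formula for $f_t$, we conclude that
$|Df_t(x)y|\le F_t(x)\|y\|_{-2-\delta}$, where
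$$
F_t(x)=C_{\varphi,\tau,\eta}\Big(t^{-\gamma}
+\int_0^ts^{-\gamma}\,\E\big(1+V(X^x(s))\big)\,ds\Big).
$$
From now on we compose $f_t$, $F_t$ and $V$ with $\Pi_N$. All moments of $V$
under $\mu$ are bounded uniformly in $N$. By stationarity,
\begin{equation}\label{gradient}
\sup_N\int_0^\tau\|F_t\|_{L^{2p}(\mu)}\,dt<\infty .
\end{equation}

Insert $\chi(\Pi_Nx/\rho)f_t(x)$ into \eqref{weak}, where $\chi$ is a smooth
compactly supported function equal to $1$ near $0$. Multiply by $e^{-t}$,
integrate in $t$, and let $\rho\to\infty$. The terms containing derivatives of
$\chi$ vanish in the limit, by \eqref{gradient} and dominated convergence.
This gives
\begin{equation}\label{duality}
\int(\varphi-e^{-\tau}f_\tau)h\,d\mu=\int_0^\tau e^{-t}\int
\Big(Df_t\,(\Pi_NB-B^N)+\eta Vf_t\Big)h\,d\mu\,dt .
\end{equation}
The random field $(-\Delta)^{-1-\delta/2}(\Pi_NB-B^N)$ is stationary in space
and belongs to the second chaos. By \eqref{moment} and dominated convergence,
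its variance at a point tends to $0$. Since moments in a fixed chaos are
equivalent, $\|\Pi_NB-B^N\|_{-2-\delta}\to0$ in $L^{2p}(\mu)$. Letting
$N\to\infty$ in \eqref{duality} and using \eqref{gradient}, we get
$$
\Big|\int\varphi h\,d\mu\Big|\le\|\varphi\|_\infty\|h\|_{L^{p'}(\mu)}
\Big(e^{-\tau}+\eta\sup_N\|V\|_{L^p(\mu)}\Big).
$$
As $\tau$, $\eta$ and $\varphi$ are arbitrary, $h=0$.
\end{proof}

\begin{theorem}\label{NS}
The Kolmogorov operator of the two-dimensional Navier--Stokes equation with
space-time white noise is $L^p$-unique with respect to the enstrophy measure,
for every $\nu>0$ and every $1\le p<\infty$. The same holds for \eqref{sde}
with the Euler nonlinearity and any $\theta>\frac12$.
\end{theorem}

\noindent
The theorem persists if, in the spirit of \cite{Sa}, a Coriolis term
$\beta\,\partial_{\xi_1}(-\Delta)^{-1}x$ is added to the drift. In
\eqref{hier} this adds a purely imaginary multiplier to $1+\nu S$, which
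affects neither Proposition \ref{poly} nor Proposition \ref{liouville}. In
Proposition \ref{allp} it adds a bounded linear term to the equation for $J$.

\subsection{Modified surface quasi-geostrophic equations}

For small $\ve$, about $1/\ve$ dyadic scales contribute comparably to $B_k$.
The following lemma makes this precise.

\begin{lemma}\label{check}
Let $0<\ve\le\frac14$ and $z=2-\ve$. Then ${\bf (A_0)}$ holds with an absolute
constant $K$, and ${\bf (A_1)}$ holds with $\Lambda=c_0\ve^{-1/2}$ for an
absolute constant $c_0>0$.
\end{lemma}

\begin{proof}
If $l+m=k$ and $|m|\le|l|$, then $|l|\ge\frac12|k|$. By \eqref{kernel},
$$
\sum_{l+m=k}\frac{|c(l,m)|^2}{|l||m|}
\le4|k|\sum_{|m|\le|k|}|m|^{-1-2\ve}+2|k|^4\sum_{|m|>|k|}|m|^{-4-2\ve}
\le C|k|^{2-2\ve},
$$
uniformly in $\ve\le\frac14$. This is ${\bf (A_0)}$.

For ${\bf (A_1)}$, let $P=2^j|k|$ with $j\ge5$, and parametrize the pairs by
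$y=m-l\in k+2\Z^2$. Then $2\,l^\perp\cdot m=k^\perp\cdot y$ and
$|m|^2-|l|^2=k\cdot y$. Consider those $y$ with
$\frac94P\le|y|\le\frac{15}4P$ whose angle with $k$ lies in
$[\frac\pi6,\frac\pi3]$. This region contains a disc of radius $P/2\ge16$, so
there are at least $c_1P^2$ such points. For each of them $P\le|l|,|m|<2P$,
and the mean value theorem gives
$$
|c(l,m)|\ge c_2P^{-3-\ve}\,|k^\perp\cdot y|\,|k\cdot y|
\ge c_3|k|^2P^{-1-\ve}.
$$
The constants $c_i>0$ are absolute. Summing over $j$, we find
$$
b(k)^2\ge c_1c_3^2\,|k|^{4-2\ve}\sum_{j\ge5}2^{-2\ve j}
\ge\frac{c_0^2}{\ve}\,|k|^{2z}.
$$
\end{proof}

\noindent
Theorems \ref{unique} and \ref{nonunique} now determine the threshold.

\begin{theorem}\label{SQG}
Let $B$ be given by \eqref{active} with $0<\ve<1$. There is an absolute
constant $\ve_0>0$ such that the following holds.
\begin{enumerate}
\item[(i)] If $\nu>0$ and $\theta>1-\frac\ve2$, then $L$ is $L^p$-unique for
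$1\le p\le2$.
\item[(ii)] Let $1<p<\infty$ and $\ve\le\ve_0\min(1,p-1)^2$. If
$\theta<1-\frac\ve2$ and $\nu\ge0$, or if $\theta=1-\frac\ve2$ and
$0\le\nu\le1$, then $L$ is not $L^p$-unique.
\item[(iii)] If $\ve\le\ve_0$, the Liouville operator
$i\sum_kB_k\partial_k$, defined on $\test$, has deficiency indices
$(\infty,\infty)$ in $L^2(\mu)$.
\end{enumerate}
In particular, for $\ve\le\ve_0$ and $0<\nu\le1$, the operator $L$ is
$L^2$-unique if and only if $\theta>1-\frac\ve2$.
\end{theorem}

\begin{proof}
Part (i) follows from \eqref{moment} and Theorem \ref{unique}. Part (ii)
follows from Lemma \ref{check} and Theorem \ref{nonunique}, with
$\ve_0=\min\big(\frac14,c_0^2(C_0K)^{-2}\big)$. For (iii) let $\nu=0$. The
operator $iL$ is symmetric, because $L$ is a real derivation and
$\int L\varphi\,d\mu=0$. By Theorem \ref{nonunique}, one of its deficiency
spaces has infinite dimension. The unitary map induced by $x\mapsto-x$
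transforms $L$ into $-L$, and therefore exchanges the two deficiency spaces.
\end{proof}

\end{document}
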